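\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{Non-uniqueness of extremals for the fractional Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the extremals of the sharp Sobolev inequality in the homogeneous space $\mathcal{D}^{s,p}(\R^n)$ are in general not unique up to translations, dilations and multiplication by constants. In every sufficiently large dimension, and for every value of $sp$ close enough to $2$, there is an exponent $p$ near $n/4$ for which the set of nonnegative extremals is disconnected. The main tool is an exact one-dimensional expression for the seminorm of a radial function when $sp=2$. It allows us to show that the height of the extremals jumps as $p$ varies.
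\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The sharp fractional Sobolev inequality}
Let $0<s<1<p<\infty$ with $sp<n$, and set
\[
[u]^p_{W^{s,p}(\R^n)}=\iint_{\R^n\times\R^n}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy,\qquad q=p^\star_s=\frac{np}{n-sp}.
\]
The homogeneous space $\mathcal{D}^{s,p}(\R^n)$ is the completion of $C_c^\infty(\R^n)$ for this seminorm. Brasco, G\'omez-Castro and V\'azquez \cite[Theorem 3.1]{BGV} identify it with the space of all $u\in L^q(\R^n)$ having finite seminorm. Consequently, all such functions satisfy
\begin{equation}\label{sob}
\cS_{s,p}\,\|u\|^p_{L^q(\R^n)}\le [u]^p_{W^{s,p}(\R^n)},
\end{equation}
where $\cS_{s,p}>0$ is the best constant for test functions. An \emph{extremal} is a function $u\not\equiv0$ which gives equality in \eqref{sob}. The first open question of \cite[Section 6]{BGV} asks for the sharp constant and the extremals of this inequality.

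\subsection{The uniqueness problem}
Translations, dilations and multiplications by nonzero constants map extremals to extremals. In the classical cases, these operations generate all the extremals from a single function. This is due to Aubin \cite{Au} and Talenti \cite{Ta} for $s=1$, and to Lieb \cite{Lieb} for $p=2$, see also \cite{CLO,CT}. For $p=1$ the extremals are multiples of characteristic functions of balls, by Frank and Seiringer \cite{FS}.

For general $p$, Brasco, Mosconi and Squassina proved the following facts \cite[Theorem 1.1 and Proposition 3.1]{BMS}:
\begin{equation}\label{bms}
\begin{gathered}
\text{extremals exist; each of them is bounded and, up to a change}\\
\text{of sign and a translation, nonnegative, radial and nonincreasing.}
\end{gathered}
\end{equation}
They also found the exact rate of decay, and conjectured that the extremals again form a single family, generated by
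\begin{equation}\label{conj}
\big(1+|x|^{\frac{p}{p-1}}\big)^{\frac{sp-n}{p}}.
\end{equation}
Marano and Mosconi \cite{MM} studied the asymptotics in the Hardy--Sobolev case. More recently, Xu and Yang \cite{XY} obtained symmetry and decay for all continuous nonnegative finite energy solutions of the Euler--Lagrange equation, when $p\le2$. Whatever the profile may be, the basic question is whether there is only one. We are not aware of a published answer for any $0<s<1$ and $p\notin\{1,2\}$.

\subsection{Main result: a jump of the height}
We show that uniqueness is false in general. To tell extremals apart, fix $\vartheta\in(0,1)$. For a bounded $u\in L^q(\R^n)\setminus\{0\}$, define the level $h_\vartheta(u)>0$ and the \emph{height} $\Theta(u)$ by
\begin{equation}\label{height}
\int_{\R^n}\big(|u|^q-h_\vartheta(u)^q\big)_+\,dx=\vartheta\int_{\R^n}|u|^q\,dx,\qquad \Theta(u)=\log\frac{\|u\|_{L^\infty(\R^n)}}{h_\vartheta(u)}.
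\end{equation}
The height is invariant under the three symmetries of \eqref{sob}. Let $n$ be large and put
\begin{equation}\label{ppm}
L=\log\frac n2,\qquad p_\pm=\Big(\frac12\pm\frac{\log L}{4L}\Big)\Big(\frac n2-1\Big).
\end{equation}
For $sp=2$ and a suitable absolute constant $\vartheta$, we establish three facts.

\subsubsection*{\sc Low extremals} For $p=p_+$, every extremal has $\Theta<\frac35L$, see Lemma \ref{lem:low}.

\subsubsection*{\sc Forbidden heights} For $p_-\le p\le p_+$, no extremal has $\frac35L\le\Theta\le\frac9{10}L$, see Proposition \ref{prop:forbidden}.

\subsubsection*{\sc High extremals} For $p=p_-$, every extremal has $\Theta>\frac9{10}L$, see Proposition \ref{prop:high}.

\medskip
By compactness, these facts persist for $sp$ near $2$, and a low extremal and a high one must coexist at some intermediate exponent. This gives our main result, Theorem \ref{thm:main}:
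\begin{quote}
\emph{for every large $n$ and every $\sigma$ close enough to $2$, there are $p\in(p_-,p_+)$ and $s=\sigma/p$ such that \eqref{sob} has two extremals which are not related by translations, dilations and multiplications. The set of nonnegative extremals is then disconnected.}
\end{quote}
In particular, neither \eqref{conj} nor any other single profile describes the extremals for all exponents. Nor can uniqueness be restored by enlarging the symmetries to a connected group.

\medskip
Here is the picture behind the proof. We look at how the mass $\int u^q$ is distributed among the levels $\{u=e^t\}$. The energy mainly couples the level $t$ with the level $t-L$, and the mass gathers in lumps at mutual distance $L$. Above the highest lump of non-negligible mass, it may be convenient to add a thin spike of height about $L$. Whether this is so depends on a parameter $T$, which goes from small to large as $p$ decreases from $p_+$ to $p_-$. A shorter spike would have to lean on levels lying between two lumps, and these carry too little mass. Thus the spike cannot grow gradually.

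\begin{remark}
Several of our devices are classical. We use the level set decomposition of the seminorm, as in \cite{AL,FS}, and a variational form of the sliding method \cite{BN}. The splitting in Lemma \ref{lem:lattice} is a quantitative form of Lions' exclusion of dichotomy \cite{Lions}. There, exponential concentration is derived from a Poincar\'e inequality, following Gromov and Milman \cite{GM}. Our result contrasts with the recent uniqueness theorem of Lu \cite{Lu} for the Hardy--Littlewood--Sobolev inequality.
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:2} contains the facts which hold for all exponents. In Section \ref{sec:3} we reduce the case $sp=2$ to a problem on the real line. Upper and lower bounds for its minimizers are proved in Sections \ref{sec:4} and \ref{sec:5}, and are combined in Section \ref{sec:6}. After some comments, Appendix \ref{app} collects two comparison lemmas, whose proofs rely only on Section \ref{sec:3}.

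\section{Preliminaries}\label{sec:2}

\subsection{Level sets}
We write $B_R$ for the ball of radius $R$ centered at the origin, and $\omega_n=|B_1|$. A function is \emph{symmetric decreasing} if it is nonnegative, radial and nonincreasing. If $u\in L^q(\R^n)$ is such a function, we define $R(h)$ by $|\{u>h\}|=\omega_nR(h)^n$. Then
\begin{equation}\label{mass}
\int_{\R^n}(u^q-k^q)_+\,dx=q\,\omega_n\int_k^\infty h^{q-1}R(h)^n\,dh,\qquad k\ge0.
\end{equation}
Conversely, every nonincreasing $R\ge0$ for which the right-hand side is finite at $k=0$ comes from such a function. For $0\le R\le R'$ and $0<\sigma<n$, let
\[
I_\sigma(R,R')=\int_{B_R}\int_{\R^n\setminus B_{R'}}\frac{dy\,dx}{|x-y|^{n+\sigma}}\in[0,\infty].
\]
The identity $(a-b)_+^p=p(p-1)\iint_{b<h'<h<a}(h-h')^{p-2}\,dh'\,dh$ gives
\begin{equation}\label{layer}
[u]^p_{W^{s,p}(\R^n)}=\int_0^\infty P_u(h)\,dh,\qquad P_u(h)=2p(p-1)\int_0^h(h-h')^{p-2}I_{sp}\big(R(h),R(h')\big)\,dh'.
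\end{equation}

\begin{lemma}\label{lem:I}
The function $I_\sigma$ is homogeneous of degree $n-\sigma$. The quotient $R^{-n}I_\sigma(R,R')$ is nondecreasing in $R\in(0,R']$, and is not smaller than $n\omega_n^2(R')^{-\sigma}/\sigma$. Moreover,
\begin{equation}\label{I2}
I_2(R,R')=\frac{n\,\omega_n^2}{2}\,\frac{R^n}{(R')^2-R^2},\qquad 0<R\le R'.
\end{equation}
\end{lemma}
\begin{proof}
Homogeneity is clear. For $|y|>R'$, the function $x\mapsto|x-y|^{-n-\sigma}$ is subharmonic in $B_{R'}$. Its mean over $B_R$ therefore increases with $R$, starting from $|y|^{-n-\sigma}$. This proves the second claim.

For \eqref{I2}, let $|y|>R$ and $D=|y|^2-R^2$. The inversion $\xi=(x-y)/|x-y|^2$ maps $B_R$ onto the ball $B^*$ with center $-y/D$ and radius $R/D$, which does not contain the origin. Since $|\xi|^{2-n}$ is harmonic there,
\[
\int_{B_R}\frac{dx}{|x-y|^{n+2}}=\int_{B^*}|\xi|^{2-n}\,d\xi=\omega_n\frac{R^n\,|y|^{2-n}}{(|y|^2-R^2)^2}.
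\]
We conclude by integrating over $|y|>R'$.
\end{proof}

The upper levels of an extremal never carry a larger share of the energy than of the mass.

\begin{lemma}\label{lem:share}
Let $u$ be a symmetric decreasing extremal with $\|u\|_{L^q}=1$. For every $k\ge0$,
\[
\int_k^\infty P_u(h)\,dh\le\cS_{s,p}\int_{\R^n}(u^q-k^q)_+\,dx.
\]
\end{lemma}
\begin{proof}
Call $E$ the integral on the left and $m$ the one on the right. For $0<\theta<1$, replace $R(h)$ by $\theta R(h)$ for $h>k$. The new function is still nonincreasing. By Lemma \ref{lem:I}, the new value of $P_u(h)$ is at most $\theta^{n-sp}P_u(h)$ for $h>k$. It is unchanged for $h\le k$. Thus \eqref{sob} gives
\[
\cS_{s,p}\big(1-(1-\theta^n)m\big)^{\frac{n-sp}{n}}\le\cS_{s,p}-(1-\theta^{n-sp})E.
\]
Equality holds at $\theta=1$, and we compare the derivatives there.
\end{proof}

\subsection{Continuity of the height}
\begin{lemma}\label{lem:compact}
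Fix $n$ and $\vartheta\in(0,1)$, and let $0<s<1<p$ with $sp<n$.
\begin{enumerate}
\item[(i)] Let $(s_j,p_j)\to(s,p)$ and let $u_j$ be an extremal for $(s_j,p_j)$. Then there is an extremal $u$ for $(s,p)$ such that $\Theta(u_j)\to\Theta(u)$ along a subsequence.
\item[(ii)] The function $\Theta$ is continuous on the set of extremals for $(s,p)$, with the topology of $\mathcal{D}^{s,p}(\R^n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{bms} and the symmetries, we may take $u_j$ symmetric decreasing, with $\|u_j\|_{L^\infty}=\|u_j\|_{L^{q_j}}=1$. The Sobolev quotient of a fixed test function is continuous in the exponents. Hence $\limsup_j\cS_{s_j,p_j}\le\cS_{s,p}$.

By Lemma \ref{lem:share} and \eqref{mass}, there are levels $h<1$ arbitrarily close to $1$ where $P_{u_j}(h)\le CR_j(h)^n$, with $C$ independent of $j$. For $k<h$, Lemma \ref{lem:I} gives $P_{u_j}(h)\ge c\,(h-k)^{p_j-1}R_j(h)^nR_j(k)^{-s_jp_j}$. Therefore
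\begin{equation}\label{novanish}
R_j(k)\ge c_k>0\qquad\text{for every }k\in(0,1),
\end{equation}
uniformly in $j$. We also have $\omega_nR_j(h)^nh^{q_j}\le1$. By Helly's theorem, along a subsequence $R_j$ converges pointwise to a nonincreasing $R$. This defines a function $u$, and $\|u\|_{L^\infty}=1$ by \eqref{novanish}.

For each $k>0$ the quantities \eqref{mass} converge, by dominated convergence. In particular $N=\|u\|_{L^q}^q$ belongs to $(0,1]$. We pass to the limit in Lemma \ref{lem:share} by Fatou's lemma, and then let $k\to0$. Together with \eqref{sob}, this yields
\[
\cS_{s,p}N^{p/q}\le[u]^p_{W^{s,p}(\R^n)}\le\cS_{s,p}N.
\]
Hence $N=1$ and $u$ is an extremal. Since \eqref{mass} is strictly decreasing in $k\in(0,1)$, we get $h_\vartheta(u_j)\to h_\vartheta(u)$.

(ii) Let $u_j\to u$ be extremals. They converge in $L^q$, so that $h_\vartheta(u_j)\to h_\vartheta(u)$ and $\|u\|_{L^\infty}\le\liminf_j\|u_j\|_{L^\infty}$. By \eqref{novanish} and scaling, for each $k<1$ the integral of $|u_j|^q$ over $\{|u_j|>k\|u_j\|_{L^\infty}\}$ stays away from zero. Its integral over $\{|u_j|>\lambda\}$ tends to zero for each $\lambda>\|u\|_{L^\infty}$. Hence $\limsup_j\|u_j\|_{L^\infty}\le\|u\|_{L^\infty}$.
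\end{proof}

\section{The case $sp=2$}\label{sec:3}

In Sections \ref{sec:3}--\ref{sec:5} and in the appendix, we take $sp=2$ and $p_-\le p\le p_+$. We set
\[
d=\frac n2,\qquad L=\log d,\qquad\mu=\frac{p}{d-1}=\frac qd,\qquad\eps=d^{-\mu},\qquad T=\eps^2d.
\]
By \eqref{ppm}, $\mu$ tends to $1/2$ as $n\to\infty$, and
\begin{equation}\label{T}
L^{-1/2}\le T\le L^{1/2},\qquad T=L^{-1/2}\ \text{ for }p=p_+,\qquad T=L^{1/2}\ \text{ for }p=p_-.
\end{equation}
Thus $\eps$ equals $d^{-1/2}$ up to a power of $L$. The letters $C$, $c$ and $K$, with or without indices, denote positive \emph{absolute} constants. All the statements hold for $n\ge n_0$, where the absolute constant $n_0$ is enlarged finitely many times.

\subsection{A problem on the real line}
With a symmetric decreasing $u\in L^q(\R^n)$ we associate
\[
w(t)=e^{\mu t}R(e^t)^2,\qquad t\in\R.
\]
We call $w\ge0$ \emph{admissible} if $e^{-\mu t}w(t)$ is nonincreasing and $w\in L^d(\R)$. For $\tau>0$, let
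\[
\alpha=\alpha(\tau)=e^{-\mu\tau},\qquad G(\tau)=\frac{(1-e^{-\tau})^{p-2}\,e^{-(1+\mu)\tau}}{\mathrm{B}(1+\mu,p-1)},
\]
where $\mathrm B$ is Euler's Beta function. Then $G$ is a probability density on $(0,\infty)$, and we write $G*f(t)=\int_0^\infty G(\tau)f(t-\tau)\,d\tau$. Define
\[
\cN(w)=\int_\R w^d\,dt,\qquad\cE(w)=\int_\R\int_0^\infty G(\tau)\,F_\tau\big(w(t),w(t-\tau)\big)\,d\tau\,dt,\qquad F_\tau(a,b)=\frac{a^d}{b-\alpha a}.
\]
It is understood that $F_\tau(0,b)=0$, and that $F_\tau(a,\alpha a)=+\infty$ for $a>0$.

We insert \eqref{I2} in \eqref{layer}, and substitute $h=e^t$ and $h'=e^{t-\tau}$. Since $q-p=\mu$, the powers of $e^t$ cancel, and we find
\[
\|u\|_{L^q}^q=q\,\omega_n\,\cN(w),\qquad[u]^p_{W^{s,p}(\R^n)}=n\,\omega_n^2\,p(p-1)\,\mathrm{B}(1+\mu,p-1)\,\cE(w).
\]
Thus the symmetric decreasing extremals correspond to the admissible functions attaining
\[
S=\min\frac{\cE(w)}{\cN(w)^{1-1/d}}.
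\]
The symmetries allow us to translate $w$ and to multiply it by a positive constant. We call \emph{minimizer} an admissible $w$ with $\cN(w)=1$ and $\cE(w)=S$. For a minimizer we set
\[
g=w^d,\qquad m(t)=\int_t^\infty g,\qquad t_*=\sup\{t:w(t)>0\}<\infty.
\]
If $m(0)=\vartheta$, then \eqref{height} and \eqref{mass} give
\begin{equation}\label{theta}
\Theta(u)=t_*.
\end{equation}
Admissibility implies $g(t-\tau)\ge e^{-q\tau}g(t)$. By integrating in $\tau$, we get
\begin{equation}\label{sup}
g\le q,\qquad w\le q^{1/d}\le1+\frac{2L}{d}\le2.
\end{equation}
Finally, for an admissible $v$ we put $\psi_v=d\,(1/v-1)_+$, and we write $\psi=\psi_w$. Observe that
\begin{equation}\label{psi}
g\ge e^{-\psi},\qquad\psi\le d\,(1/w-1)+g.
\end{equation}
Both follow from $d\,(1/w-1)\ge-\log g\ge-g$.

\subsection{The kernel}
To absorb the singularity of $F_\tau$ at $\tau=0$, we use
\[
G^*(\tau)=\frac{G(\tau)}{(1-e^{-\tau})^2},\qquad\text{so that}\qquad G\le\frac{G}{(1-\alpha)^2}\le\frac{G}{(1-\sqrt\alpha)^2}\le CG^*.
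\]
We also set $H=\int_0^\infty G/(1-\alpha)\,d\tau$.

\begin{lemma}
We have
\begin{gather}
G^*(\tau)\le Ce^{-|\tau-L|}\ \text{ for }\tau>0,\qquad G^*(\tau)\le C\exp\big(-\tfrac14e^{L-\tau}\big)\ \text{ for }0<\tau\le L,\label{Gup}\\
G(\tau)\ge c\,e^{-2(\tau-L)}\ \text{ for }\tau\ge L,\label{Glow}\\
G*f(t-r)\le e^{2r}\,G*f(t)\ \text{ for }f\ge0,\ r\ge0,\label{harnack}\\
c\,\eps\le\int_0^\infty\alpha\,G\,d\tau\le H-1\le C\int_0^\infty\alpha\,G^*\,d\tau\le C\eps.\label{eps}
\end{gather}
\end{lemma}
\begin{proof}
The number $\mathrm B(1+\mu,p-1)$ is comparable to $d^{-1-\mu}$, and $p-4\ge d/3$. Hence
\[
G^*(\tau)\le C\exp\big(-(1+\mu)(\tau-L)-\tfrac13e^{L-\tau}\big),
\]
which implies \eqref{Gup}. For $\tau\ge L$ we have $(1-e^{-\tau})^{p-2}\ge(1-1/d)^d\ge1/4$, and \eqref{Glow} follows. The function $e^{2\tau}G(\tau)$ is increasing, which gives \eqref{harnack}. Finally, \eqref{eps} follows from \eqref{Gup}, \eqref{Glow} and $\alpha=\eps\,e^{-\mu(\tau-L)}$.
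\end{proof}

\subsection{The value of the minimum}
From now on, $\rho(t)=\operatorname{dist}(t,L\mathbb Z)$.

\begin{lemma}\label{lem:S}
We have $|S-H|\le C/d$. Moreover, for every minimizer and every $-\infty\le t_0<t_*$,
\begin{equation}\label{source}
\frac1{m(t_0)}\int_{t_0}^\infty g\;(G*\psi)\,dt\le C\Big(1+\eps\min\Big\{d,\ \log\frac1{m(t_0)}\Big\}\Big).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Part 1: upper bound for $S$.} We test with $v=e^{-\lambda/d}$, where $\lambda(t)=\rho(t)+|t|/L$. The difference $\Delta=\lambda(t-\tau)-\lambda(t)$ satisfies $|\Delta|\le\min\{2\tau,1+2|\tau-L|\}$. In particular, $v$ is admissible and $e^{-\Delta/d}\ge\sqrt\alpha$. Thus
\[
\frac{F_\tau(v(t),v(t-\tau))}{v(t)^{d-1}}=\frac1{e^{-\Delta/d}-\alpha}\le\frac1{1-\alpha}+\frac{e^{|\Delta|/d}-1}{(1-\alpha)(1-\sqrt\alpha)}.
\]
By \eqref{Gup}, we get $\cE(v)\le(H+C/d)\int v^{d-1}$. Now $c\le\cN(v)\le C$, and
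\[
\int v^{d-1}\le\cN(v)+\frac1d\int\lambda\,e^{-\lambda/2}\le\cN(v)+\frac Cd.
\]
Therefore $S\le H+C/d$.

\smallskip\noindent\textbf{Part 2: the remaining estimates.} Write $m=m(t_0)$, and let $\langle\cdot\rangle$ be the mean with respect to $g\,dt/m$ on $(t_0,t_*)$. A tilde indicates evaluation at $t-\tau$. We expand $F_\tau$ in a geometric series. Then Lemma \ref{lem:share} reads
\begin{equation}\label{series}
\sum_{j\ge0}\int_0^\infty\alpha^j\,G\;\big\langle w^j\,\widetilde w^{\,-j-1}\big\rangle\,d\tau\le S.
\end{equation}
The term $j=0$ equals $\langle G*(1/w)\rangle$. For $j\ge1$, we use \eqref{sup}, Jensen's inequality and $\langle\widetilde g/g\rangle\le1/m$ to get
\[
\big\langle w^j\,\widetilde w^{\,-j-1}\big\rangle\ge q^{-\frac1d}\big\langle(\widetilde g/g)^{-\frac{j+1}d}\big\rangle\ge q^{-\frac1d}m^{\frac{j+1}d}\ge1-\frac{\log q+(j+1)\log(1/m)}{d}.
\]
We sum over $j\ge1$, and use \eqref{eps} and $\eps\log q\le1$. This gives
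\begin{equation}\label{source1}
\big\langle G*(1/w-1)\big\rangle\le S-H+\frac Cd\Big(1+\eps\log\frac1m\Big).
\end{equation}
If instead we drop the terms $j\ge1$ in \eqref{series}, the left-hand side of \eqref{source1} is bounded by $S-1\le C\eps$.

By \eqref{psi} and $G*g\le C$, we have $0\le G*\psi\le d\;G*(1/w-1)+C$. Together with Part 1, the two bounds prove \eqref{source}. Taking $m=1$ in \eqref{source1}, we also get $S\ge H-C/d$.
\end{proof}

For $0\le\delta\le1$ we have $(1+\delta)^{1-1/d}\ge1+\delta-2\delta/d$. Hence there is $K_1$ such that, for every admissible $v$,
\begin{equation}\label{gain}
\cN(v)\ge1+\delta\quad\Longrightarrow\quad\cE(v)\ge S+\Big(H-\frac{K_1}d\Big)\delta.
\end{equation}

\subsection{The first variation}
Let $v$ be admissible and $v(t)>0$. We define
\begin{align*}
\cO_v(t)&=\int_0^\infty G(\tau)\left[\frac1{v(t-\tau)-\alpha v(t)}+\frac{\alpha\,v(t)}{d\,\big(v(t-\tau)-\alpha v(t)\big)^2}\right]d\tau,\\
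\cI_v(t)&=\frac1{d\,v(t)^{d-1}}\int_0^\infty G(\tau)\,\frac{v(t+\tau)^d}{\big(v(t)-\alpha v(t+\tau)\big)^2}\,d\tau.
\end{align*}
These describe the interaction of the level $t$ with the lower and the upper levels, respectively. Formally, $\cO_v-\cI_v$ is the derivative of $\cE$ with respect to $v^d$. We will not use a pointwise Euler--Lagrange equation. It is replaced by the comparison principles of Lemma \ref{lem:slide}.

\section{Upper bounds: the forbidden heights}\label{sec:4}

In this section and in the next one, $w$ is an arbitrary minimizer.

\subsection{A bound for the density}
We measure the mass at distance about $L$ below and above $t$ by
\[
A(t)=\int_\R e^{-|\tau-L|}g(t-\tau)\,d\tau,\qquad B(t)=\sup_{|r|\le1}\int_0^\infty G^*(\tau)\,g(t+r+\tau)\,d\tau.
\]

\begin{lemma}\label{lem:upper}
There is $K_2$ with the following property. If $0\le Y\le d/10$,
\[
A(t_0)\le e^{-K_2(1+\eps Y)}\qquad\text{and}\qquad B(t_0)\le e^{-Y},
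\]
then $g(t_0)\le e^{-Y}$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:slide}(i) with $\overline w(t)=\exp(-Y/d+\mu|t-t_0|/2)$. Let $\theta\ge1$ and $v=\min\{w,\theta\overline w\}$, and take $t$ with $a=\theta\overline w(t)<w(t)$. Then $a\ge e^{-Y/d}$, and $|t-t_0|\le1$ by \eqref{sup}.

Since $v(t)-\alpha v(t+\tau)\ge a(1-\sqrt\alpha)$, we have
\[
\cI_v(t)\le\frac{C\,B(t_0)}{d\,a^{d+1}}\le\frac Cd.
\]
For $b>\alpha a$, the inequality $x\ge1+\log x$ gives
\[
\frac1{b-\alpha a}=\sum_{j\ge0}\alpha^ja^jb^{-j-1}\ge\frac1{1-\alpha}+\frac{\alpha\log a-\log b}{(1-\alpha)^2}.
\]
We use this with $b=v(t-\tau)\le w(t-\tau)$. The measure $G(1-\alpha)^{-2}d\tau$ has mass between $1$ and $C$, and the integral of $g(t-\tau)$ against it is at most $CA(t_0)$. For $K_2$ large, Jensen's inequality and \eqref{eps} thus yield
\[
\cO_v(t)\ge H+\frac1d\Big(\log\frac1{A(t_0)}-C-C\eps Y\Big).
\]
By Lemma \ref{lem:S}, we get $\cO_v(t)-\cI_v(t)>S$ if $K_2$ is large enough. Hence $w\le\overline w$ almost everywhere. Since $w(t_0)\le e^{\mu r}w(t_0-r)$ for $r>0$, this inequality holds at $t_0$.
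\end{proof}

\subsection{The highest lump}
The next lemma says that the levels on which $t_1$ leans can only be sustained by mass located near $t_1$ or above it.

\begin{lemma}\label{lem:support}
There is $K_3$ such that, if $G*\psi(t_1)\le X$ and $1\le X\le1/(K_3\eps)$, then
\[
m(t_1-\log X-K_3)\ge e^{-K_3X}.
\]
\end{lemma}
\begin{proof}
Let $K=2e^{2K_2}+2$ and $J=[t_1-L-K,t_1-L]$. By \eqref{Glow}, $\int_J\psi\le C_1X$. We set $Y=C_1X$, and we take $K_3\ge C_1$, so that $\eps Y\le1$. The set $J\cap\{\psi\ge Y\}$ has measure at most $1$. As $\int A=2$, the set $\{A>e^{-2K_2}\}$ has measure at most $K-2$. By \eqref{psi}, there is then $t_0\in J$ with
\[
g(t_0)>e^{-Y}\qquad\text{and}\qquad A(t_0)\le e^{-2K_2}.
\]
Lemma \ref{lem:upper} forces $B(t_0)>e^{-Y}$.

Let $j\ge K+1$. In the definition of $B(t_0)$, the levels below $t_1-j$ correspond to $\tau\le L+K+1-j$. By \eqref{Gup},
\[
B(t_0)\le C\,m(t_1-j)+C\exp\big(-\tfrac14e^{j-K-1}\big).
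\]
For $j=\log X+C_2$ with $C_2$ large, the last term is at most $e^{-Y}/2$. Hence $m(t_1-j)\ge c\,e^{-C_1X}$, and the claim follows for $K_3$ large.
\end{proof}

We can now choose the number $\vartheta$ in \eqref{height}.

\begin{lemma}\label{lem:gap}
There are absolute constants $\vartheta\in(0,1)$ and $K_4$ such that, if $m(0)=\vartheta$, then
\[
m(\log Z+K_4)\le e^{-Z/\eps}\qquad\text{for every }1\le Z\le L.
\]
\end{lemma}
\begin{proof}
Suppose that $m(t)>e^{-Z/\eps}$. By \eqref{source}, there is $t_1>t$ with $G*\psi(t_1)\le CZ$. Since $\eps L\to0$, Lemma \ref{lem:support} applies, and gives
\[
m(t-\log Z-C_3)\ge e^{-C_3Z}.
\]
The right-hand side is larger than $e^{-1/\eps}$. We can thus repeat the argument with $Z=1$, and obtain $m(t-\log Z-2C_3)\ge e^{-C_3}$. With $\vartheta=e^{-C_3}/2$ and $K_4=2C_3$, this implies $t<\log Z+K_4$.
\end{proof}

\emph{From now on, $\vartheta$ is this constant, and $w$ is translated so that $m(0)=\vartheta$.} By Lemma \ref{lem:gap} with $Z=1$, and by \eqref{source} with $t_0=-\infty$,
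\begin{equation}\label{lump}
\int_0^{K_4}g\,dt\ge\frac\vartheta2,\qquad\int_\R g\;(G*\psi)\,dt\le C.
\end{equation}
Taking $t_0=t_*-1$ in \eqref{source}, we also find that
\begin{equation}\label{top}
\text{there is }t_1\in(t_*-1,t_*]\text{ such that }G*\psi(t_1)\le C\eps d=CT/\eps.
\end{equation}

\begin{lemma}\label{lem:low}
If $p=p_+$, then $t_*<\frac35L$.
\end{lemma}
\begin{proof}
Let $t_1$ be as in \eqref{top}, and $X=CT/\eps$. Since $T=L^{-1/2}$, we have $K_3X<1/\eps$. Lemma \ref{lem:support} gives $m(t_1-\log X-K_3)>e^{-1/\eps}$. Then Lemma \ref{lem:gap} gives $t_1<\log X+K_3+K_4$. As $X\le C\sqrt d$, we obtain $t_*\le L/2+C$.
\end{proof}

\subsection{Concentration near a lattice}
\begin{lemma}\label{lem:lattice}
We have $\displaystyle\int_{\{\rho\ge L/20\}}g\,dt\le Cd^{-c}$.
\end{lemma}
\begin{proof}
We split $w$ into two pieces and apply the sharp inequality to both. A tilde again indicates evaluation at $t-\tau$.

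\smallskip\noindent\textbf{Part 1: the splitting.} Let $\gamma\in(0,1/4)$, to be chosen later. The constants below do not depend on it. On $\{w>0\}$, define
\[
y=t-\frac1\mu\log w,\qquad\xi=e^{\gamma(\rho(y)-L/2)}\in(0,1],\qquad\chi_\pm=\frac12\pm\frac\xi4,\qquad w_\pm=w\,\chi_\pm^{1/d},
\]
and let $w_\pm=0$ elsewhere. The function $y$ is nondecreasing in $t$, and $e^{-\mu t}w_\pm=e^{-\mu y}\chi_\pm^{1/d}$ is a decreasing function of $y$. Thus $w_\pm$ are admissible. Set
\[
\beta=\frac{\widetilde w}{\widetilde w-\alpha w}=\frac1{1-e^{-\mu(y-\widetilde y)}}.
\]
Since $|\xi-\widetilde\xi|\le\min\{1,y-\widetilde y\}$, we have $\beta\,|\xi-\widetilde\xi|\le C$. Consequently
\[
\frac{F_\tau(w_\pm,\widetilde w_\pm)}{F_\tau(w,\widetilde w)}=\frac{\chi_\pm^{1-1/d}}{1+\beta\big((\widetilde\chi_\pm/\chi_\pm)^{1/d}-1\big)}=\chi_\pm\Big(1-\frac1d\log\chi_\pm+\frac\beta d\log\frac{\chi_\pm}{\widetilde\chi_\pm}\Big)+O(d^{-2}),
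\]
with a uniform remainder. Let
\[
\mathsf h(x)=-\sum_\pm\Big(\frac12\pm\frac x4\Big)\log\Big(\frac12\pm\frac x4\Big),\qquad d\pi=G\,F_\tau(w,\widetilde w)\,d\tau\,dt.
\]
From $\sum_\pm\chi_\pm\log(\chi_\pm/\widetilde\chi_\pm)\le\sum_\pm(\chi_\pm-\widetilde\chi_\pm)^2/\widetilde\chi_\pm$, we get
\[
\cE(w_+)+\cE(w_-)\le S+\frac1d\int\Big(\mathsf h(\xi)+C\beta\,|\xi-\widetilde\xi|^2\Big)\,d\pi+\frac C{d^2}.
\]
On the other hand, $\cN(w_\pm)=\frac12\pm\frac14\overline\xi$, where $\overline\xi=\int g\,\xi$. So the left-hand side is at least $S\big(1+\mathsf h(\overline\xi)/d\big)$.

Consider the probability measure $d\pi_0=g(t)\,G(\tau)\,d\tau\,dt$. By \eqref{sup} we have $\pi\ge q^{-1/d}\pi_0$, and $\pi$ has mass $S=1+O(\eps)$. Hence the total variation of $\pi-\pi_0$ is at most $C\eps$. The integrand above is bounded, and $\mathsf h''\le-1/4$. We conclude that
\begin{equation}\label{poincare}
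V:=\int g\,(\xi-\overline\xi)^2\,dt\le C\int\beta\,|\xi-\widetilde\xi|^2\,d\pi_0+C\eps.
\end{equation}

\smallskip\noindent\textbf{Part 2: conclusion.} By \eqref{lump}, $\pi_0(\{\widetilde w<3/4\})\le C/d$. On the set $\{w<1/2,\ \widetilde w\ge3/4\}$ we have $g\le(2/3)^d\,\widetilde g$, so its measure is at most $(2/3)^d$. Using also \eqref{Gup}, we get
\begin{equation}\label{bad}
\pi_0\big(\{w<1/2\}\cup\{\widetilde w<3/4\}\cup\{\tau<5\}\big)\le\frac Cd,\qquad\text{and thus}\qquad\int_{\{w<1/2\}}g\,dt\le\frac Cd.
\end{equation}
Where $w\ge1/2$, we have $|y-t|\le2$. Outside the first set in \eqref{bad} we therefore have $y-\widetilde y\ge1$, and so $\beta\le C$. There, the periodicity of $\rho$ also gives
\[
|\xi-\widetilde\xi|\le\xi\,\big(e^{\gamma(|\tau-L|+4)}-1\big).
\]
Then \eqref{poincare} and \eqref{Gup} imply $V\le C\gamma^2\int g\,\xi^2+C\eps$.

By \eqref{lump} and \eqref{bad}, the integral of $g$ over $[0,K_4]\cap\{w\ge1/2\}$ is at least $\vartheta/4$. On this set, $\xi\le\xi_0:=e^{K_4+2}d^{-\gamma/2}$. Hence $V\ge\frac\vartheta8\int g\,(\xi-\xi_0)_+^2$, and
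\[
\int g\,\xi^2\le CV+2\xi_0^2\le C\gamma^2\int g\,\xi^2+Cd^{-\gamma}.
\]
We fix $\gamma$ so small that $C\gamma^2\le1/2$. On $\{\rho\ge L/20\}\cap\{w\ge1/2\}$ we have $\xi^2\ge c\,d^{\gamma/10-\gamma}$. The lemma follows, by using \eqref{bad} once more.
\end{proof}

\subsection{The forbidden heights}
\begin{proposition}\label{prop:forbidden}
For every $p\in[p_-,p_+]$, we have $t_*\notin[\frac35L,\frac9{10}L]$.
\end{proposition}
\begin{proof}
Assume the contrary, and take $t_1$ as in \eqref{top}. By \eqref{Glow} and \eqref{psi}, there is $t_0\in[t_1-L-1,t_1-L]$ such that
\begin{equation}\label{lean}
g(t_0)\ge e^{-CT/\eps}\ge e^{-CL^{1/2}/\eps}.
\end{equation}
Observe that $-\frac25L-2\le t_0\le-\frac1{10}L$.

If $|\tau-L|\le L/20$, then $\rho(t_0-\tau)\ge L/20$. Lemma \ref{lem:lattice} thus gives
\[
A(t_0)\le Cd^{-c}+e^{-L/20}\le e^{-c'L}.
\]
In the definition of $B(t_0)$, the levels below $\log L+K_4$ correspond to $\tau\le0.41L$. By \eqref{Gup} and Lemma \ref{lem:gap} with $Z=L$,
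\[
B(t_0)\le C\exp\big(-\tfrac14d^{\,0.59}\big)+Ce^{-L/\eps}\le C'e^{-L/\eps}.
\]
Lemma \ref{lem:upper} therefore applies with $Y=L^{3/4}/\eps$. It gives $g(t_0)\le e^{-L^{3/4}/\eps}$, which contradicts \eqref{lean}.
\end{proof}

\section{Lower bounds: the birth of a spike}\label{sec:5}

We bound $w$ from below, first near $-L$ and then near $0$. This will show that the levels slightly below $0$ can sustain a spike when $T$ is large.

\subsection{Two lower bounds}
\begin{lemma}\label{lem:lower1}
There is $K_5$ such that $g(t)\ge e^{-K_5|t+L|}$ for almost every $t\le-L-1$.
\end{lemma}
\begin{proof}
By \eqref{lump}, there is $t_1\in[0,K_4]$ with $G*\psi(t_1)\le C$. By \eqref{Glow}, the integral of $\psi$ over $[-L-1,-L]$ is at most $C$. By \eqref{psi} and Jensen's inequality, the integral of $g$ over the same interval is at least $c$. Using \eqref{lump} again, we find $t_2\in[-L-1,-L]$ with $G*\psi(t_2)\le C$.

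Let $t\le-L-1$ and $r=|t+L|\ge1$. From \eqref{harnack}, \eqref{Glow} and \eqref{lump} we obtain
\[
G*\psi(t)\le Ce^{2r},\qquad\int_0^\infty G(\tau)\,g(t+\tau)\,d\tau\ge c\,e^{-2r}.
\]
We apply Lemma \ref{lem:slide}(ii) with $\underline w(t)=e^{-K_5|t+L|/d}$ for $t\le-L-1$. Let $0<\theta\le1$ and $v=\max\{w,\theta\underline w\}$, and take $t$ with $a=\theta\underline w(t)>w(t)$.

For $\tau\ge1$ we have $G^*\le CG$. For $\tau<1$ we have $\psi_v(t-\tau)\le2d/a$, and $G^*(\tau)\le e^{-cd}$. Since $\psi_v\le\psi$, this gives $G^**\psi_v(t)\le Ce^{2r}/a$. By Lemma \ref{lem:out},
\[
\cO_v(t)\le H+\frac{Ce^{2r}}{d\,a}.
\]
Moreover, $a^{-d}\ge e^{K_5r}$, so that
\[
\cI_v(t)\ge\frac1{d\,a^{d+1}}\int_0^\infty G(\tau)\,g(t+\tau)\,d\tau\ge\frac{c\,e^{(K_5-2)r}}{d\,a}.
\]
As $a\le1\le r$, we get $\cO_v(t)-\cI_v(t)<H-K_1/d$ for $K_5$ large.
\end{proof}

We set $M=2\log L$. By \eqref{Gup},
\begin{equation}\label{negligible}
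\int_0^{L-M+1}G^*\,d\tau\le d^{-2}.
\end{equation}

\begin{lemma}\label{lem:lower2}
There is $K_6$ such that $g(t)\ge e^{-K_6|t|/\eps}$ for almost every $t\le-M$.
\end{lemma}
\begin{proof}
We first claim that
\begin{equation}\label{claim}
G^**\psi(t)\le C|t|\qquad\text{for }-L-1\le t\le-M.
\end{equation}
If $t-\tau\le-L-1$, then Lemma \ref{lem:lower1} gives $\psi(t-\tau)\le K_5\,r\,e^{K_5r/d}$, with $r=|t|+|\tau-L|$. By \eqref{Gup}, these values of $\tau$ contribute at most $C|t|$.

The other values satisfy $\tau\le L-M+1$. By \eqref{lump}, $w\ge1/2$ at some point of $[0,K_4]$. Admissibility then gives $w\ge c\,\eps\ge1/d$ on $[-L-1,0]$, and so $\psi\le d^2$ there. Thus \eqref{claim} follows from \eqref{negligible}.

We now apply Lemma \ref{lem:slide}(ii) with $\underline w(t)=e^{-K_6|t|/(\eps d)}$ for $t\le-M$. Let $0<\theta\le1$ and $v=\max\{w,\theta\underline w\}$, and take $t$ with $a=\theta\underline w(t)>w(t)$. By Lemma \ref{lem:lower1}, up to a null set we have $t\ge-L-1$. Hence $K_6|t|/(\eps d)\le1$ and $1-a\ge K_6|t|/(2\eps d)$. Lemma \ref{lem:out} and \eqref{claim} give
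\[
\cO_v(t)-\cI_v(t)\le\cO_v(t)\le H-\frac{(cK_6-C)\,|t|}{d}<H-\frac{K_1}d,
\]
for $K_6$ large.
\end{proof}

\subsection{Construction of the spike}
\begin{proposition}\label{prop:high}
If $p=p_-$, then $t_*>\frac9{10}L$.
\end{proposition}
\begin{proof}
Assume that $t_*\le\frac9{10}L$. Let $\hat t=L-2M$ and $J=[\hat t-1,\hat t\,]$. Then $w=0$ on $J$. We consider the admissible competitor
\[
v=\max\{w,\underline w\},\qquad\underline w(t)=\tfrac12\,e^{-\mu(\hat t-t)/2}\ \text{ for }t\le\hat t,\qquad\underline w(t)=0\ \text{ for }t>\hat t.
\]
With $\delta=\int_J\underline w^{\,d}\in(0,1)$, we have $\cN(v)\ge1+\delta$. We estimate $\cE(v)$ by separating three sets of values of $t$.

\smallskip\noindent\textbf{Estimate on $J$.} Let $t\in J$. If $t-\tau\le-M$, then Lemma \ref{lem:lower2} gives
\[
\psi_v(t-\tau)\le\frac{K_6\,r}\eps\,e^{K_6r/(\eps d)},\qquad r=2M+1+|\tau-L|.
\]
Otherwise $\tau\le L-M$ and $v(t-\tau)\ge\underline w(t-\tau)\ge1/d$. By \eqref{Gup} and \eqref{negligible}, we get $G^**\psi_v(t)\le CM/\eps$. Since $v(t)\le1/2$, Lemma \ref{lem:out} yields
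\[
\cO_v(t)\le H-c\,\eps+\frac{CM}{\eps d}=H-\eps\Big(c-\frac{CM}T\Big)\le H-c'\eps.
\]
In the last step we used that $T=L^{1/2}$ and $M=2\log L$. Thus $J$ contributes at most $(H-c'\eps)\,\delta$ to $\cE(v)$.

\smallskip\noindent\textbf{Estimate on $\{\underline w>w\}\setminus J$.} By the first bound in Lemma \ref{lem:out}, the contribution of this set is at most
\[
d\int_{-\infty}^{\hat t-1}\underline w^{\,d-1}\,dt\le C\,d\,e^{-p/2}\,\delta\le\frac\delta d.
\]

\smallskip\noindent\textbf{Estimate on $\{\underline w\le w\}$.} Here $v(t)=w(t)$ and $v(t-\tau)\ge w(t-\tau)$. So the contribution is at most $\cE(w)=S$.

\smallskip
Altogether, $\cE(v)\le S+(H-c'\eps+1/d)\,\delta$. Since $\eps d\to\infty$, this contradicts \eqref{gain}.
\end{proof}

\section{Non-uniqueness}\label{sec:6}

\begin{theorem}\label{thm:main}
There are $n_0\in\mathbb N$ and $\vartheta\in(0,1)$ with the following property. For every $n\ge n_0$ there is $\delta_n>0$ such that, for every $\sigma\in(2-\delta_n,2+\delta_n)$, one can find
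\[
p\in(p_-,p_+)\qquad\text{and}\qquad s=\frac\sigma p
\]
for which the Sobolev inequality \eqref{sob} has two symmetric decreasing extremals $u_1,u_2$ with
\[
\frac{\|u_1\|_{L^\infty(\R^n)}}{h_\vartheta(u_1)}<\Big(\frac n2\Big)^{3/5},\qquad\frac{\|u_2\|_{L^\infty(\R^n)}}{h_\vartheta(u_2)}>\Big(\frac n2\Big)^{9/10}.
\]
In particular, $u_2$ is not of the form $a\,u_1(\lambda(x-x_0))$. Moreover, $u_1$ and $u_2$ lie in different connected components of the set of nonnegative extremals in $\mathcal{D}^{s,p}(\R^n)$.
\end{theorem}
\begin{proof}
Fix $n\ge n_0$, and let $\vartheta$ be given by Lemma \ref{lem:gap}. Consider the following statements about the extremals for the exponents $(\sigma/p,p)$:
\begin{enumerate}
\item[(a)] for $p\in[p_-,p_+]$, none of them has $\Theta\in[\frac35L,\frac9{10}L]$;
\item[(b)] for $p=p_+$, all of them have $\Theta<\frac35L$;
\item[(c)] for $p=p_-$, all of them have $\Theta>\frac9{10}L$.
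\end{enumerate}
For $\sigma=2$ they follow from Proposition \ref{prop:forbidden}, Lemma \ref{lem:low} and Proposition \ref{prop:high}, in view of \eqref{bms} and \eqref{theta}. If one of them failed along a sequence $\sigma_j\to2$, then by Lemma \ref{lem:compact}(i) it would fail for $\sigma=2$. Hence all three hold for $|\sigma-2|<\delta_n$, with a suitable $\delta_n>0$.

Fix such a $\sigma$. Let $\mathcal P_1$ be the set of $p\in[p_-,p_+]$ for which some extremal has $\Theta\le\frac35L$. Let $\mathcal P_2$ be the set of those for which some extremal has $\Theta\ge\frac9{10}L$. Both sets are closed, by Lemma \ref{lem:compact}(i). They cover $[p_-,p_+]$, by \eqref{bms} and (a). By (b) and (c), we have $p_+\in\mathcal P_1\setminus\mathcal P_2$ and $p_-\in\mathcal P_2\setminus\mathcal P_1$.

An interval is connected, so there is $p\in\mathcal P_1\cap\mathcal P_2$, and $p\ne p_\pm$. This provides $u_1$ and $u_2$, with strict inequalities by (a). They are not related by the symmetries, because $\Theta$ is invariant. The last assertion follows from (a) and Lemma \ref{lem:compact}(ii).
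\end{proof}

\begin{remark}
Suitable multiples of $u_1$ and $u_2$ are positive least energy solutions of the critical equation $(-\Delta_p)^su=u^{p^\star_s-1}$ in $\R^n$. Hence the ground states of this equation are not unique up to translations and scalings. The proof also shows that on the segment $sp=\sigma$, $p_-\le p\le p_+$, one cannot select extremals whose height depends continuously on $p$.
\end{remark}

\section{Comments and open questions}

\noindent\textbf{1.} We have not computed $n_0$, and the value given by our estimates is very large. We do not know whether uniqueness can fail in low dimensions.

\medskip
\noindent\textbf{2.} The theorem provides an exceptional exponent $p$ for each value of $sp$ near $2$. It does not exclude that uniqueness holds for almost every pair $(s,p)$. It would be interesting to decide this, and to know whether $\cS_{s,p}$ fails to be differentiable at the exceptional pairs.

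\medskip
\noindent\textbf{3.} A formal iteration of Section \ref{sec:5} suggests that for $sp=2$ a new spike appears when $\eps^kd$ is of order one, for each $k\ge2$. This would produce a jump near each value $p=n/(2k)$. We have only treated $k=2$.

\appendix

\section{Comparison lemmas}\label{app}

We keep the notation of Section \ref{sec:3}.

\begin{lemma}\label{lem:out}
Let $v\le2$ be admissible. Let $t$ be such that $a=v(t)\in(0,1]$ and $v(t-\tau)\ge\sqrt{\alpha(\tau)}\,a$ for every $\tau>0$. Then
\[
\cO_v(t)\le\frac da\qquad\text{and}\qquad\cO_v(t)\le H-c\,\eps\,(1-a)+\frac Cd\big(1+G^**\psi_v(t)\big).
\]
\end{lemma}
\begin{proof}
Let $b=v(t-\tau)$ and $D=b-\alpha a$. Then
\[
(1-\sqrt\alpha)\sqrt\alpha\,a\le(1-\sqrt\alpha)\,b\le D\le2.
\]
By \eqref{Gup}, we get $a\,\cO_v(t)\le C\int\alpha^{-1/2}G^*\,d\tau\le C\eps^{-1/2}\le d$. For the second bound, we write
\[
\frac1D-\frac1{1-\alpha}=\frac{(1-b)-\alpha(1-a)}{(1-\alpha)D}\le\frac{\psi_v(t-\tau)}{d\,(1-\sqrt\alpha)^2}-\frac{\alpha\,(1-a)}2.
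\]
We also have
\[
\frac{\alpha a}{D^2}\le\frac1{(1-\sqrt\alpha)^2\,b}\le\frac{1+\psi_v(t-\tau)}{(1-\sqrt\alpha)^2}.
\]
We integrate against $G$ and use \eqref{eps}.
\end{proof}

\begin{lemma}[Sliding]\label{lem:slide}
Let $w$ be a minimizer.
\begin{enumerate}
\item[(i)] Let $\overline w(t)=\exp(-Y/d+\mu|t-t_0|/2)$, and $v_\theta=\min\{w,\theta\overline w\}$ for $\theta\ge1$. Assume that for every $\theta\ge1$,
\[
\cI_{v_\theta}\le1\quad\text{and}\quad\cO_{v_\theta}-\cI_{v_\theta}>S\qquad\text{a.e. on }\{w>\theta\overline w\}.
\]
Then $w\le\overline w$ almost everywhere.
\item[(ii)] Let $Y\ge0$ and $1\le\Lambda\le q/2$. Let $\underline w(t)=\exp\big(-(Y+\Lambda(\hat t-t))/d\big)$ for $t\le\hat t$, extended by zero. Let $v_\theta=\max\{w,\theta\underline w\}$ for $0<\theta\le1$. Then the hypotheses of Lemma \ref{lem:out} hold for $v_\theta$ at each point of $\{w<\theta\underline w\}$. If, for every $0<\theta\le1$,
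\[
\cO_{v_\theta}-\cI_{v_\theta}<H-\frac{K_1}d\qquad\text{a.e. on }\{w<\theta\underline w\},
\]
then $w\ge\underline w$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $v_\theta$ is admissible. Let $Z_\theta=\{v_\theta\ne w\}$. For fixed $t$, we have $\theta\,\partial_\theta v_\theta=v_\theta\,1_{Z_\theta}$ for almost every $\theta$. Consequently, the measure
\[
\nu=d\;v_\theta(t)^d\,1_{Z_\theta}(t)\,dt\,\frac{d\theta}\theta
\]
has total mass $\delta=|\cN(v_1)-1|$, and $\delta\le1$. We have to prove that $\delta=0$.

For almost every $(t,\tau)$ with $w(t)>0$, we have $w(t-\tau)>\alpha w(t)$, because $\cE(w)<\infty$. The barriers satisfy the same strict inequality wherever they are positive. Hence the function
\[
\theta\mapsto F_\tau\big(v_\theta(t),v_\theta(t-\tau)\big)
\]
is locally Lipschitz for almost every $(t,\tau)$. It tends to $F_\tau(w(t),w(t-\tau))$ as $\theta\to\infty$ in case (i), and as $\theta\to0$ in case (ii). With $D=b-\alpha a$, we have
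\[
a\,\partial_aF_\tau=d\,a^d\Big(\frac1D+\frac{\alpha a}{d\,D^2}\Big)\ge0,\qquad b\,\partial_bF_\tau=-\frac{a^d\,b}{D^2}\le0.
\]
We integrate the chain rule in $\theta$, and arrange the terms so that all of them are nonnegative. We then integrate with respect to $G\,d\tau\,dt$, replacing $t$ by $t+\tau$ in the term containing $\partial_bF_\tau$. Tonelli's theorem gives
\begin{align*}
\cE(w)+\int\cI_{v_\theta}\,d\nu&=\cE(v_1)+\int\cO_{v_\theta}\,d\nu&&\text{in case (i)},\\
\cE(v_1)+\int\cI_{v_\theta}\,d\nu&=\cE(w)+\int\cO_{v_\theta}\,d\nu&&\text{in case (ii)}.
\end{align*}

In case (i), the left-hand side is finite. If $\delta>0$, we get $\cE(v_1)<S(1-\delta)\le S\,\cN(v_1)^{1-1/d}$, which is impossible.

In case (ii), for $t\in Z_\theta$ we have
\[
v_\theta(t-\tau)\ge\theta\underline w(t)\,e^{-\Lambda\tau/d}\ge\sqrt\alpha\,v_\theta(t).
\]
Together with \eqref{sup}, this shows that Lemma \ref{lem:out} applies. Its first bound implies that $\int\cO_{v_\theta}\,d\nu$ is finite. If $\delta>0$, we get $\cE(v_1)<S+(H-K_1/d)\,\delta$, which contradicts \eqref{gain}.
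\end{proof}

\end{document}
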